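\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb,mathtools,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\supp}{supp}
\DeclarePairedDelimiterX{\inp}[2]{\langle}{\rangle}{#1,#2}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
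\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\setlist{nosep,font=\upshape}

\begin{document}

\title{SKT manifolds and simplicial volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that a compact SKT manifold of non-zero simplicial volume is
  projective and of general type, provided its fundamental group
  satisfies the strong Novikov conjecture, as linear groups and word
  hyperbolic groups do. This holds in every dimension and no symmetry is
  assumed. It follows that a compact SKT manifold with the homotopy type
  of a closed negatively curved manifold has ample canonical bundle,
  that closed non-Hermitian locally symmetric spaces of non-compact type
  carry no SKT structure, and that Siu's strong rigidity theorem remains
  true with SKT in place of K\"ahler.
\end{abstract}

\subjclass[2020]{Primary: 53C55, Secondary: 32J27, 53C23, 58J22}

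\maketitle

\tableofcontents

\section{Introduction}

A Hermitian manifold \( (X,g,J) \) of complex dimension \( n \) is called
\emph{strong K\"ahler with torsion} (SKT), or pluriclosed, when its
fundamental form obeys \( \partial\db\omega=0 \). This says that the
torsion three-form of the Bismut connection is closed~\cite{Bi}, a
condition that also underlies supersymmetric sigma models and generalized
K\"ahler geometry~\cite{GHR}. Every compact complex surface has such a
metric~\cite{Gau}.

For \( n\geq 3 \) the basic problem is to decide which manifolds are SKT,
and which of these fail to be K\"ahler. Much of what is known concerns
invariant structures on Lie groups. Nilpotent SKT algebras are classified
in dimensions six and eight \cite{FPS},~\cite{EFV} and always have step at
most two~\cite{AN}. Solvable ones are classified in dimension
four~\cite{MS}, and Freibert and Swann~\cite{FS} describe large families
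of two-step solvable examples in all dimensions. In the other direction,
an SKT manifold is conjectured to be K\"ahler if it is compact and either
tamed by a symplectic form~\cite{ST} or balanced~\cite{FV}; see
\cite{CC},~\cite{Kw} for recent work in the homogeneous setting.

Far less is known about what the topology alone says. Solvmanifolds and
torus bundles, the usual sources of aspherical non-K\"ahler examples, have
vanishing simplicial volume in the sense of Gromov~\cite{Gr1}. At the
opposite extreme lie the manifolds of negative curvature and the locally
symmetric spaces of non-compact type. K\"ahler structures on the latter
are controlled by harmonic maps \cite{Siu1},~\cite{CT}. Jost and
Yau~\cite{JY} extended this method to metrics with
\( \partial\db\omega^{n-2}=0 \), which is the SKT condition when
\( n=3 \) but is a different condition for larger~\( n \). For
\( n\geq4 \) we are not aware of any example in the literature of a closed
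almost complex manifold that has been shown to carry no SKT structure.

Here we prove, in Theorem~\ref{th:main}, that \emph{a compact SKT manifold
of non-zero simplicial volume is projective and of general type, whenever
its fundamental group satisfies the strong Novikov conjecture}. The
condition on the group is known for linear groups, word hyperbolic groups
and fundamental groups of non-positively curved manifolds. In fact it is
enough that one bounded cohomology class of such a group, of degree
\( 2n \) or \( 2n-1 \), pulls back non-trivially to~\( X \). We thus obtain
unconditional results for negatively curved manifolds in
Corollary~\ref{co:negative} and for locally symmetric spaces in
Corollary~\ref{co:symmetric}. For instance, no closed real hyperbolic
manifold of dimension at least four is SKT for any complex structure. We
do not know whether the Novikov hypothesis can be removed in general.

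When \( X \) is already K\"ahler, the question whether non-zero simplicial
volume forces general type was raised by Zhang~\cite{Zh} and answered for
threefolds in~\cite{NZ}. Our main point is that the K\"ahler property is
itself a consequence.

The proof follows the plan of Gromov's work on K\"ahler hyperbolic
manifolds~\cite{Gr2}, developed further by Campana~\cite{Cam} and
Koll\'ar~\cite{Ko}: index theory produces holomorphic forms on a covering
space, and these produce a big line bundle. Two things have to be
supplied. First, on a general complex manifold index theory only detects
forms of type \( (0,q) \), and there is no Hodge symmetry to turn them into
holomorphic forms. On an SKT manifold a substitute is provided by the
lowest degree case of Cavalcanti's twisted Hodge theory~\cite{Cav}.
Second, the forms we find are only approximately holomorphic. Their limits
have coefficients in a tempered representation, and we compare the
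resulting map to a projective Hilbert space with bounded cohomology. This
step adapts the spherical volume estimate of Besson, Courtois and
Gallot~\cite{BCG}; limits of the regular representation appear in that
context in the work of Song~\cite{So}.

The paper is arranged as follows.

Section~\ref{sec:Dirac} constructs a Dirac operator on the forms of type
\( (p,0) \) and gives a direct proof of the \( L^2 \) identity that it
satisfies on SKT manifolds. In Section~\ref{sec:almost}, this identity is
combined with index theory to find almost holomorphic forms on covering
spaces.

The next two sections do not use the SKT condition.
Section~\ref{sec:tempered} passes from almost holomorphic sections to a
nowhere vanishing holomorphic section of a line bundle with tempered
coefficients. Section~\ref{sec:bounded} shows that the rank of such a
section limits the degrees in which bounded classes can survive.

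Section~\ref{sec:main} assembles the main theorem and its consequences.
It also shows, in Theorem~\ref{th:Todd} and with no hypothesis on the
group, that an aspherical compact SKT manifold of non-zero Todd genus is
projective. The facts we quote about particular groups are listed in the
appendix.

\section{A Dirac operator on SKT manifolds}
\label{sec:Dirac}

In this section \( (M,g,J) \) is a Hermitian manifold of complex dimension
\( n \), not necessarily compact, with fundamental form \( \omega \) and
volume form \( \vol=\omega^n/n! \).

\begin{notation}
  We write \( A^{p,q} \) for the smooth forms of type \( (p,q) \) and put
  \( A^{\bullet,q}=\bigoplus_p A^{p,q} \). The pointwise Hermitian
  product \( \inp{\cdot}{\cdot} \) is linear in its first argument,
  \( (\cdot,\cdot) \) and \( \norm{\cdot} \) are the \( L^2 \) product and
  norm, and \( \Lambda \) is the adjoint of \( \omega\wedge\cdot \). For a
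  \( k \)-form \( v \), we set \( v^t=(-1)^{k(k-1)/2}v \).
\end{notation}

On complex forms of mixed degree, define an operator \( \delta \) and a
function-valued sesquilinear pairing \( B \) by
\begin{equation*}
  \delta u=du+i\,\partial\omega\wedge u,\qquad
  B(u,v)\,\vol=i^{-n}\bigl(e^{i\omega}\wedge u\wedge\overline v^{\,t}\bigr)_{2n},
\end{equation*}
where the subscript selects the part of degree \( 2n \). We have
\( \delta^2u=i\,\db\partial\omega\wedge u \), so \( \delta^2=0 \) exactly
when \( g \) is SKT.

\begin{lemma}
  \label{le:Stokes}
  For compactly supported forms \( u \) and \( v \),
  \begin{equation*}
    \int_M B(\delta u,v)\,\vol=\int_M B(u,\delta v)\,\vol.
  \end{equation*}
\end{lemma}

\begin{proof}
  Let \( u \) and \( v \) have degrees \( k \) and \( l \). Both sides
  vanish unless \( k+l \) is odd. Comparing the signs in \( (\cdot)^t \) in
  degrees \( l \), \( l+1 \) and \( l+3 \) gives
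  \begin{equation*}
    (\overline{\delta v})^t
    =(-1)^l\bigl(d(\overline v^{\,t})+i\,\db\omega\wedge\overline v^{\,t}\bigr).
  \end{equation*}
  Therefore
  \begin{equation*}
    d\bigl(e^{i\omega}\wedge u\wedge\overline v^{\,t}\bigr)
    =e^{i\omega}\wedge\bigl(\delta u\wedge\overline v^{\,t}
    +(-1)^{k+l}u\wedge(\overline{\delta v})^t\bigr),
  \end{equation*}
  and we apply Stokes' theorem to the part of degree \( 2n \).
\end{proof}

Forms of types \( (p,q) \) and \( (p',q') \) are \( B \)-orthogonal unless
\( p-q=p'-q' \). Hence the spaces \( A^{p,0}\oplus A^{p+1,1} \), for
\( -1\leq p\leq n \), are mutually \( B \)-orthogonal. On each of them,
\( B \) is a difference of two squares.

\begin{lemma}
  \label{le:algebra}
  For \( a,a'\in A^{p,0} \) and \( w,w'\in A^{p+1,1} \),
  \begin{equation*}
    B(a+w,a'+w')
    =(-1)^p\bigl(\inp{a-i\Lambda w}{a'-i\Lambda w'}-\inp{w}{w'}\bigr).
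  \end{equation*}
\end{lemma}

\begin{proof}
  If \( u \) and \( v \) are primitive of type \( (r,s) \), with
  \( k=r+s\leq n \), then Weil's formula \cite[Proposition~1.2.31]{Hu}
  reads
  \begin{equation*}
    \inp uv\,\vol=(-1)^{k(k+1)/2}\,i^{s-r}\,
    u\wedge\overline v\wedge\frac{\omega^{n-k}}{(n-k)!}.
  \end{equation*}
  It follows that \( B(u,v)=(-1)^r\inp uv \) for such forms.

  Put \( m=n-p \) and \( \epsilon=(-1)^p \). Write
  \( w=w_0+\omega\wedge b \) with \( w_0 \) primitive and
  \( b\in A^{p,0} \), and likewise for \( w' \). We have \( w_0=0 \) if
  \( m\leq1 \) and \( \omega^{m-1}\wedge w_0=0 \) otherwise. So \( w_0 \) is
  \( B \)-orthogonal to \( a' \) and \( \omega\wedge b' \), and similarly
  with the arguments exchanged. Also
  \( B(w_0,w_0')=-\epsilon\inp{w_0}{w_0'} \). Comparing the coefficients
  of \( \omega^m \), \( \omega^{m-1} \) and \( \omega^{m-2} \) in
  \( e^{i\omega} \), and using \( (\omega\wedge v)^t=-\omega\wedge v^t \),
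  we find
  \begin{alignat*}{2}
    B(a,a')&=\epsilon\inp a{a'},&\qquad
    B(\omega\wedge b,a')&=-im\epsilon\inp b{a'},\\
    B(a,\omega\wedge b')&=im\epsilon\inp a{b'},&
    B(\omega\wedge b,\omega\wedge b')&=m(m-1)\epsilon\inp b{b'}.
  \end{alignat*}
  These terms add up to the stated expression, since \( \Lambda w=mb \)
  and \( \inp w{w'}=\inp{w_0}{w_0'}+m\inp b{b'} \).
\end{proof}

For \( x\in A^{\bullet,0} \) we have \( \delta x=\partial x+Dx \), where
\begin{equation}
  \label{eq:D}
  Dx=\db x+i\,\partial\omega\wedge x\in A^{\bullet,1}.
\end{equation}
Lemma~\ref{le:algebra} now singles out the operator
\begin{equation*}
  P\colon A^{\bullet,0}\to A^{\bullet,0},\qquad Px=i\,\partial x+\Lambda Dx,
\end{equation*}
which exchanges forms of even and odd degree.

\begin{proposition}
  \label{pro:identity}
  The operator \( P \) is formally self-adjoint and differs from
  \( i(\partial-\partial^*) \) by a term of order zero. If \( g \) is SKT,
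  then
  \begin{equation}
    \label{eq:identity}
    \norm{Px}=\norm{Dx}
  \end{equation}
  for every compactly supported \( x\in A^{\bullet,0} \).
\end{proposition}

\begin{proof}
  Let \( x,y\in A^{\bullet,0} \) have compact support, with all degrees in
  \( x \) of parity \( e \) and all degrees in \( y \) of parity \( e+1 \).
  The components of \( \delta x \) lie in the spaces
  \( A^{p,0}\oplus A^{p+1,1} \) with \( p\equiv e+1 \pmod 2 \), and
  \( \partial x-i\Lambda Dx=-iPx \). Lemmas \ref{le:Stokes}
  and~\ref{le:algebra} give
  \begin{equation*}
    (-1)^{e+1}(-iPx,y)=(-1)^e(x,-iPy),
  \end{equation*}
  that is, \( (Px,y)=(x,Py) \). The part of \( P \) that raises the degree
  is \( i\partial+i\Lambda(\partial\omega\wedge\cdot) \). The part that
  lowers the degree must be its adjoint, so
  \( P-i(\partial-\partial^*) \) has order zero.

  If \( g \) is SKT, the same two lemmas give
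  \begin{equation*}
    (-1)^{e+1}\bigl(\norm{Px}^2-\norm{Dx}^2\bigr)
    =\int_M B(\delta x,\delta x)\,\vol=\int_M B(x,\delta^2x)\,\vol=0.
  \end{equation*}
  Both \( P \) and \( D \) send forms of opposite parity to orthogonal
  forms, so \eqref{eq:identity} holds for all~\( x \).
\end{proof}

\begin{remark}
  Equation~\eqref{eq:identity} is a form of the lowest degree case of the
  identity between Laplacians in~\cite{Cav}. For a K\"ahler metric it is
  the equality \( \Delta_\partial=\Delta_{\db} \) on \( A^{\bullet,0} \).
\end{remark}

\section{Almost holomorphic forms on covering spaces}
\label{sec:almost}

From here on, \( X \) is a compact connected Hermitian manifold of complex
dimension \( n\geq1 \), \( \Gamma \) is a countable group and
\( \rho\colon\pi_1(X)\to\Gamma \) is a homomorphism. Let \( \hX\to X \) be
the associated principal \( \Gamma \)-covering, which may be disconnected.
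Bundles, metrics and operators are lifted to \( \hX \) without change of
notation. The maps induced by the classifying map \( X\to B\Gamma \) are
written \( \rho_* \) and~\( \rho^* \).

\begin{definition}
  We call \( \rho \) \emph{essential} if \( \rho_*[X]\neq0 \) in
  \( H_{2n}(\Gamma;\bR) \). The group \( \Gamma \) satisfies the
  \emph{strong Novikov conjecture} if the assembly map
  \begin{equation}
    \label{eq:assembly}
    K_j(B\Gamma)\otimes\bQ\to K_j(C^*_r\Gamma)\otimes\bQ
  \end{equation}
  is injective for \( j=0,1 \).
\end{definition}

This property passes from \( \Gamma \) to \( \Gamma\times\bZ \), because
the assembly map of \( \Gamma\times\bZ \) in either degree is the direct
sum of the two assembly maps of \( \Gamma \).

We need three standard facts about an odd, formally self-adjoint operator
\( Q \) on \( X \) that agrees with a \( \mathrm{spin}^c \) Dirac operator
up to order zero. Its lift to \( \hX \) is essentially self-adjoint on
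compactly supported smooth sections. See \cite{Ros}, \cite{Roe},
\cite{Lo} for the first two facts and \cite{At} for the third.
\begin{enumerate}[label=(D\alph*)]
\item\label{it:ch} \( Q \) defines a class \( [Q]\in K_0(X) \) whose Chern
  character has component \( \pm[X] \) in \( H_{2n}(X;\bQ) \).
\item\label{it:gap} If \( 0 \) is not in the \( L^2 \) spectrum of \( Q \)
  on \( \hX \), then \eqref{eq:assembly} sends \( \rho_*[Q] \) to zero.
\item\label{it:Atiyah} If the graded index of \( Q \) on \( X \) is
  non-zero, then \( Q \) has non-zero \( L^2 \) kernel on \( \hX \).
\end{enumerate}
By Proposition~\ref{pro:identity}, the symbol of \( \sqrt2P \) is a
Clifford multiplication on a graded bundle of rank \( 2^n \). So these
facts apply to \( Q=\sqrt2P \). Its index is that of
\( \partial-\partial^* \), which by conjugation is the Todd genus
\( \chi(X,\cO_X) \).

\begin{definition}
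  A Hermitian holomorphic vector bundle \( E \) on \( X \) has
  \emph{almost holomorphic sections} on \( \hX \) if there are compactly
  supported smooth sections \( u_j \) of \( E \) over \( \hX \) with
  \( \norm{u_j}=1 \) and \( \norm{\db u_j}\to0 \).
\end{definition}

\begin{proposition}
  \label{pro:almost}
  Suppose that \( X \) is SKT.
  \begin{enumerate}[(i)]
  \item If \( \rho \) is essential and \( \Gamma \) satisfies the strong
    Novikov conjecture, then \( \Omega^p_X \) has almost holomorphic
    sections on \( \hX \) for some \( p \).
  \item If \( \chi(X,\cO_X)\neq0 \), then \( \hX \) carries a non-zero
    \( L^2 \) holomorphic \( p \)-form for some \( p \).
  \end{enumerate}
\end{proposition}

\begin{proof}
  (i) By \ref{it:ch} and naturality of the Chern character,
  \( \rho_*[Q] \) is rationally non-zero. So is its image
  under~\eqref{eq:assembly}, and \ref{it:gap} shows that \( 0 \) lies in
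  the spectrum of \( P \) on \( \hX \). Thus there are compactly supported
  \( x_j\in A^{\bullet,0}(\hX) \) with \( \norm{x_j}=1 \) and
  \( \norm{Px_j}\to0 \). By~\eqref{eq:identity}, \( \norm{Dx_j}\to0 \).

  Let \( x_j^q \) be the component of \( x_j \) of degree \( q \). Pass to
  a subsequence for which each \( \norm{x_j^q} \) converges, and let
  \( p \) be the least degree with non-zero limit. By~\eqref{eq:D},
  \begin{equation*}
    \db x_j^p=(Dx_j)^{p,1}-i\,\partial\omega\wedge x_j^{p-2}.
  \end{equation*}
  As \( \partial\omega \) is bounded, the right-hand side tends to zero in
  \( L^2 \). We take \( u_j=x_j^p/\norm{x_j^p} \).

  (ii) By \ref{it:Atiyah} there is a non-zero \( L^2 \) form \( x \) with
  \( Px=0 \), and it is smooth by ellipticity. Approximating \( x \) in the
  graph norm of \( P \) by compactly supported forms, we get \( Dx=0 \)
  from~\eqref{eq:identity}. The non-zero component of \( x \) of least
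  degree is then holomorphic.
\end{proof}

\section{Holomorphic sections with tempered coefficients}
\label{sec:tempered}

Let \( \cH \) be a unitary representation of \( \Gamma \) on a Hilbert
space, not necessarily separable. A \emph{section of} \( E\otimes\cH \)
will mean a section \( s \) over \( \hX \) with
\( s(\gamma x)=\gamma s(x) \) for all \( \gamma\in\Gamma \). Here the fibres
of \( E \) at \( x \) and \( \gamma x \) are identified and \( \gamma \) acts
on the factor~\( \cH \).

\begin{definition}
  A representation is \emph{regular} if it is \( \ell^2(\Gamma;V) \) with
  the left translation action, for some Hilbert space \( V \). We call
  \( \cH \) \emph{tempered} if, given \( v_1,\dots,v_N\in\cH \), a finite
  set \( S\subset\Gamma \) and \( \varepsilon>0 \), there are
  \( w_1,\dots,w_N \) in a regular representation with
  \begin{equation}
    \label{eq:tempered}
    \abs{\inp{\gamma v_a}{v_b}-\inp{\gamma w_a}{w_b}}<\varepsilon
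    \qquad\text{for all \( \gamma\in S \) and all \( a,b \).}
  \end{equation}
\end{definition}

Since \( \Gamma \) acts freely on \( \Gamma^r \) for \( r\geq1 \), tensor
powers of a regular representation are regular. It is enough to check
\eqref{eq:tempered} for vectors from a dense subspace. Using finite sums
of decomposable tensors, we see that tensor powers of a tempered
representation are tempered.

\subsection{Passing to a limit}

An almost holomorphic sequence may converge weakly to zero. We avoid this
by keeping track of all its translates at once.

\begin{lemma}
  \label{le:limit}
  If \( E \) has almost holomorphic sections on \( \hX \), then
  \( E\otimes\cH \) has a non-zero holomorphic section for some tempered
  \( \cH \). If \( E \) has a non-zero \( L^2 \) holomorphic section on
  \( \hX \), the same is true with \( \cH=\ell^2(\Gamma) \).
\end{lemma}

\begin{proof}
  Let \( \square \) be the Friedrichs extension of \( \db^*\db \) on
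  sections of \( E \) over \( \hX \). The spectral theorem gives
  \begin{equation*}
    \norm{e^{-\square}u_j-u_j}\leq\norm{\db u_j},\qquad
    \norm{\db e^{-\square}u_j}\leq\norm{\db u_j},\qquad
    \norm{\square^le^{-\square}u_j}\leq C_l.
  \end{equation*}
  So, giving up compact support, we may assume that \( \norm{u_j}=1 \),
  that \( \norm{\db u_j}\to0 \) and that \( \norm{\square^lu_j} \) is
  bounded in \( j \) for each \( l \). Define sections \( s_j \) of
  \( E\otimes\ell^2(\Gamma) \) by
  \begin{equation}
    \label{eq:sj}
    s_j(x)(\gamma)=u_j(\gamma^{-1}x).
  \end{equation}
  Take coordinate balls \( U'\Subset U\subset\hX \) such that the
  translates of \( U \) are disjoint. Interior elliptic estimates and the
  Sobolev inequality give
  \begin{equation*}
    \norm{u_j}^2_{C^k(\gamma U')}
    \leq C'_k\sum_{l=0}^{k+n+1}\norm{\square^lu_j}^2_{L^2(\gamma U)},
  \end{equation*}
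  with a constant independent of \( \gamma \) and \( j \). Summing over
  \( \gamma \) shows that the \( s_j \) are smooth and that their
  derivatives of each order are bounded uniformly in \( j \). In
  particular, the functions \( \abs{s_j}^2 \) and \( \abs{\db s_j}^2 \) on
  \( X \) are equicontinuous. Their integrals are \( 1 \) and
  \( \norm{\db u_j}^2 \), so \( \db s_j\to0 \) uniformly.

  Fix a non-principal ultrafilter \( \mathcal U \) on \( \mathbb N \). Let
  \( \cH \) be the ultrapower of \( \ell^2(\Gamma) \), that is, the space
  of bounded sequences with the product
  \( \lim_{\mathcal U}\inp{v_j}{v'_j} \), modulo null vectors. The group
  acts termwise. This representation is tempered, because
  \eqref{eq:tempered} holds with \( w_a \) the \( j \)th term of \( v_a \)
  for \( \mathcal U \)-almost all \( j \).

  Let \( s(x) \) be the class of the sequence \( (s_j(x)) \). Taylor's
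  formula, with remainder uniform in \( j \), shows that \( s \) is smooth
  and may be differentiated termwise. Hence \( \db s=0 \). By
  equicontinuity, \( \abs{s_j}^2\to\abs s^2 \) uniformly along
  \( \mathcal U \), so \( \abs s^2 \) has integral one.

  For the last assertion, apply \eqref{eq:sj} and the estimate following
  it to the given holomorphic section.
\end{proof}

\subsection{Reduction to a line bundle}

A \emph{modification} of \( X \) will be a bimeromorphic holomorphic map
\( \mu\colon Y\to X \) from a compact connected complex manifold. We give
\( Y \) the pulled-back covering \( \hY \).

\begin{lemma}
  \label{le:line}
  Suppose \( E\otimes\cH \) has a non-zero holomorphic section. Then there
  are an integer \( r\geq1 \), a modification \( \mu\colon Y\to X \), a
  holomorphic line bundle \( L \) on \( Y \) with a non-zero homomorphism
  \( \iota\colon L\to\mu^*\bigwedge^rE \), and a nowhere vanishing
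  holomorphic section \( f \) of \( L\otimes\cH^{\otimes r} \).
\end{lemma}

\begin{proof}
  Let \( s \) be the section and let \( r \) be the maximal rank of the
  tensors \( s(x) \). Form the \( r \)th power \( t \) of \( s \), using the
  exterior product on \( E \) and the tensor product on \( \cH \). This is
  a holomorphic section of \( \bigwedge^rE\otimes\cH^{\otimes r} \). It has
  rank one where \( s \) has rank \( r \) and is zero elsewhere.

  For \( v\in\cH^{\otimes r} \), the partial inner product
  \( t_v=\inp tv \) is a holomorphic section of \( \bigwedge^rE \) over
  \( \hX \). By the Noether property of coherent analytic
  sheaves~\cite{GR}, the \( t_v \) generate a coherent subsheaf. It has
  rank one and is \( \Gamma \)-invariant, so it descends to a subsheaf
  \( \mathcal F\subset\bigwedge^rE \) on \( X \). The double dual \( L_0 \) of
  \( \mathcal F \) is a line bundle, the inclusion extends to
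  \( L_0\to\bigwedge^rE \), and \( \mathcal F=\mathcal I\cdot L_0 \) for a
  non-zero coherent ideal \( \mathcal I \). By Hironaka's theorem there is
  a modification \( \mu \) for which \( \mathcal I\cdot\cO_Y \) is
  invertible. Put \( L=(\mathcal I\cdot\cO_Y)\otimes\mu^*L_0 \), with its
  natural map \( \iota \). Then \( \mu^*t_v=\iota(f_v) \) for holomorphic
  sections \( f_v \) of \( L \) over \( \hY \) which have no common zero.

  On the dense open set where \( \iota\neq0 \), the conjugate linear map
  \( v\mapsto f_v(y) \) is bounded. At any other point it is a pointwise
  limit of such maps, so it is bounded by the Banach--Steinhaus theorem.
  Thus \( f_v(y)=\inp{f(y)}v \) for a unique non-zero
  \( f(y)\in L_y\otimes\cH^{\otimes r} \). The section \( f \) is weakly
  holomorphic, hence holomorphic. It is equivariant because
  \( \iota(f)=\mu^*t \).
\end{proof}

\section{Vanishing of bounded classes}
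\label{sec:bounded}

Each class in \( H^k(\Gamma;\bR) \) is represented by an alternating
invariant cocycle \( c\colon\Gamma^{k+1}\to\bR \). The class is
\emph{bounded} if \( c \) can be chosen bounded.

Let \( Y \) be a closed oriented connected manifold with a homomorphism
\( \rho\colon\pi_1(Y)\to\Gamma \) and associated covering \( \hY \).
Suppose \( p=(p_\gamma)_{\gamma\in\Gamma} \) is a smooth, locally finite
partition of unity on \( \hY \) that is equivariant, meaning
\( p_{\gamma'\gamma}(\gamma'y)=p_\gamma(y) \). Then
\begin{equation}
  \label{eq:Whitney}
  W_p(c)=\sum_{\gamma_0,\dots,\gamma_k}c(\gamma_0,\dots,\gamma_k)\,
  p_{\gamma_0}\,dp_{\gamma_1}\wedge\dots\wedge dp_{\gamma_k}
\end{equation}
descends to a closed form on \( Y \) representing \( \rho^*[c] \). This is
the usual \v Cech--de~Rham formula: \( W_p(c) \) is the pull-back of the
Whitney form of \( c \) under the equivariant map
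\( y\mapsto\sum p_\gamma(y)\gamma \) to the simplex with vertex
set~\( \Gamma \).

Now let \( L \) be a complex line bundle on \( Y \) and \( f \) a nowhere
vanishing smooth section of \( L\otimes\cH \). Locally \( f=e\otimes F \),
for a frame \( e \) of \( L \) and a map \( F \) to \( \cH \). The formula
\begin{equation*}
  g_f(v,v)=\frac{\abs F^2\abs{dF(v)}^2-\abs{\inp{dF(v)}F}^2}{\abs F^4}
\end{equation*}
is independent of the frame and defines a positive semi-definite symmetric
tensor on \( Y \), the pull-back of the Fubini--Study metric.

\begin{proposition}
  \label{pro:bounded}
  Suppose that \( g_f \) has rank less than \( k \) at every point.
  \begin{enumerate}[(i)]
  \item If \( \cH \) is tempered, then \( \rho^* \) annihilates all bounded
    classes in \( H^k(\Gamma;\bR) \).
  \item If \( \cH \) is regular, then \( \rho^* \) annihilates all of
    \( H^k(\Gamma;\bR) \).
  \end{enumerate}
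\end{proposition}

\begin{proof}
  First consider any nowhere vanishing smooth section \( h \) of
  \( L\otimes\ell^2(\Gamma;V) \). Writing \( h=e\otimes F \) locally, with
  \( F=(F_\gamma) \), put \( p_\gamma=\abs{F_\gamma}^2/\abs F^2 \). These
  functions are smooth, equivariant and sum to one. At a given point we
  may choose the frame so that \( \abs F=1 \) and \( \inp{dF}F=0 \) there.
  Then \( dp_\gamma=2\operatorname{Re}\inp{dF_\gamma}{F_\gamma} \), and the
  Cauchy--Schwarz inequality gives
  \begin{equation}
    \label{eq:dp}
    \sum_\gamma\abs{dp_\gamma(v)}\leq2\,g_h(v,v)^{1/2}.
  \end{equation}
  If \( p \) is locally finite and \( c \) is bounded, then expanding the
  wedge product in~\eqref{eq:Whitney} yields
  \begin{equation}
    \label{eq:Wbound}
    \abs{W_p(c)(v_1,\dots,v_k)}
    \leq2^kk!\,\sup\abs c\,\prod_{a=1}^kg_h(v_a,v_a)^{1/2}.
  \end{equation}

  (i) We claim that there are such sections \( h \), with \( p \) locally
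  finite, for which \( g_h \) is uniformly as close to \( g_f \) as we
  wish. Give \( L \) a Hermitian metric and a unitary connection
  \( \nabla \). Then \( g_f \) is a continuous function of
  \begin{equation}
    \label{eq:jets}
    \abs f^2,\qquad\inp{\nabla f}f,\qquad\inp{\nabla f}{\nabla f},
  \end{equation}
  and \( \abs f^2 \) is bounded away from zero. So it suffices to
  approximate these three tensors uniformly.

  Choose \( \chi\in C_c^\infty(\hY) \) whose translates sum to one. The
  section \( \chi f \) and its first derivatives have compact image. Hence
  \( \chi f \) is approximated in \( C^1 \) by its orthogonal projections
  to finite-dimensional subspaces of \( \cH \). Write such a projection as
  \( \sum_{a=1}^N\varphi_a\otimes v_a \), where \( v_a\in\cH \) and the
  \( \varphi_a \) are smooth sections of \( L \) supported in
  \( \supp\chi \). Since
  \( f(y)=\sum_\gamma\gamma\bigl((\chi f)(\gamma^{-1}y)\bigr) \), with a
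  bounded number of non-zero terms, the section
  \begin{equation*}
    f'(y)=\sum_{\gamma,a}\varphi_a(\gamma^{-1}y)\otimes\gamma v_a
  \end{equation*}
  is \( C^1 \)-close to \( f \). The tensors \eqref{eq:jets} for \( f' \)
  depend on the \( v_a \) only through the numbers
  \( \inp{\gamma v_a}{v_b} \), with \( \gamma \) in the finite set
  \( S=\{\gamma:\gamma\supp\chi\cap\supp\chi\neq\varnothing\} \). Choose
  \( w_a\in\ell^2(\Gamma;V) \) as in~\eqref{eq:tempered}. By density we may
  take them to be finitely supported. For \( \varepsilon \) small, the
  section
  \begin{equation*}
    h(y)=\sum_{\gamma,a}\varphi_a(\gamma^{-1}y)\otimes\gamma w_a
  \end{equation*}
  vanishes nowhere and proves the claim.

  Fix a Riemannian metric on \( Y \). At each point take an orthonormal
  basis that diagonalises \( g_f \). Any \( k \) distinct vectors of this
  basis include a null vector of \( g_f \). So \eqref{eq:Wbound} shows that
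  \( W_p(c) \) tends to zero uniformly as \( g_h\to g_f \). All these forms
  represent \( \rho^*[c] \), so this class pairs to zero with every closed
  form, and it vanishes by Poincar\'e duality.

  (ii) Take \( h=f \). The map \( y\mapsto(p_\gamma(y)) \) is continuous
  into \( \ell^1(\Gamma) \). Thus \( \max_\gamma p_\gamma \) is a positive
  continuous function on \( Y \), with minimum \( 2\varepsilon \) say. Let
  \( \psi\geq0 \) be a smooth function on \( \bR \) that vanishes precisely
  on \( (-\infty,\varepsilon] \). Then
  \( q_\gamma=\psi(p_\gamma)/\sum_{\gamma'}\psi(p_{\gamma'}) \) is a
  locally finite equivariant partition of unity. By~\eqref{eq:dp}, each
  \( dq_\gamma \) vanishes on the null space of \( g_f \), which has
  codimension less than \( k \). So \( W_q(c)=0 \) for every
  cocycle~\( c \) of degree \( k \).
\end{proof}

\section{SKT manifolds with non-zero simplicial volume}
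\label{sec:main}

Suppose that \( X \) is SKT, that \( \rho \) is essential and that
\( \Gamma \) satisfies the strong Novikov conjecture.
Proposition~\ref{pro:almost}(i) and Lemmas \ref{le:limit}
and~\ref{le:line}, applied to \( E=\Omega^p_X \), give a modification
\( \mu\colon Y\to X \), a line bundle \( L \) and a nowhere vanishing
holomorphic section \( f \) of \( L \) with tempered coefficients. The sheaf
\( \mu^*\bigwedge^r\Omega^p_X \) injects into
\( (\Omega^1_Y)^{\otimes pr} \), and hence so does \( L \).

Write \( f=e\otimes F \) in a local holomorphic frame. Setting
\( \abs e^2=\abs F^{-2} \) defines a smooth Hermitian metric on \( L \) over
\( Y \). Its curvature form \( \theta=i\partial\db\log\abs F^2 \) satisfies
\( \theta(v,Jv)=2g_f(v,v) \). So \( \theta \) is semi-positive, and the real
rank of \( g_f \) is twice the complex rank of \( \theta \). Finally,
\( \mu \) has degree one, so \( \mu^* \) is injective on real cohomology.
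Proposition~\ref{pro:bounded}(i) now yields the following statement.

\begin{theorem}
  \label{th:essential}
  Let \( X \) be a compact connected SKT manifold and let
  \( \rho\colon\pi_1(X)\to\Gamma \) be an essential homomorphism to a group
  satisfying the strong Novikov conjecture. Then some modification \( Y \)
  of \( X \) carries a Hermitian holomorphic line bundle \( L \) such that
  \begin{enumerate}[(i)]
  \item there is a non-zero homomorphism
    \( L\to(\Omega^1_Y)^{\otimes m} \) for some \( m\geq0 \),
  \item the curvature of \( L \) is semi-positive, and
  \item if \( \nu \) is the maximal complex rank of this curvature, then
    \( \rho^* \) annihilates every bounded class of degree greater than
    \( 2\nu \).
  \end{enumerate}
\end{theorem}

When \( \nu \) is as large as possible, known results determine the nature
of \( X \).

\begin{lemma}
  \label{le:big}
  Let \( X \) be a compact connected SKT manifold. Suppose a modification
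  \( Y \) carries a line bundle \( L \) satisfying \textup{(i)} and
  \textup{(ii)} of Theorem~\ref{th:essential}, whose curvature is positive
  definite at one point. Then \( X \) is projective and of general type.
\end{lemma}

\begin{proof}
  A line bundle with semi-positive curvature that is positive somewhere is
  big, by the solution of the Grauert--Riemenschneider conjecture due to
  Siu~\cite{Siu2} and Demailly~\cite{Dem}. So \( Y \) and \( X \) are
  Moishezon. A compact SKT manifold that is bimeromorphic to a K\"ahler
  manifold is K\"ahler, by a theorem of Chiose~\cite[Theorem~2.2]{Ch}.
  Being K\"ahler and Moishezon, \( X \) is projective.

  After a further modification we may assume that \( Y \) is projective. A
  big line bundle has no non-zero map to \( \cO_Y \), so \( m\geq1 \).
  Campana and P\u aun~\cite[Theorem~7.11]{CP} prove that a projective
  manifold is of general type if a big line bundle injects into a positive
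  tensor power of its cotangent bundle. Hence \( Y \), and therefore
  \( X \), is of general type.
\end{proof}

Recall that the simplicial volume of \( X \) is the infimum of
\( \sum\abs{a_j} \) over the real singular cycles \( \sum a_j\sigma_j \)
representing \( [X] \). By Gromov's duality principle and mapping
theorem~\cite{Gr1}, it is non-zero exactly when \( H^{2n}(X;\bR) \) is
generated by the pull-back of a bounded class of \( \pi_1(X) \).

\begin{theorem}
  \label{th:main}
  Let \( X \) be a compact connected SKT manifold of complex dimension
  \( n \). Let \( \Gamma \) satisfy the strong Novikov conjecture and let
  \( \rho\colon\pi_1(X)\to\Gamma \) be a homomorphism. If
  \( \rho^*c\neq0 \) for some bounded class \( c\in H^k(\Gamma;\bR) \) with
  \( k\geq2n-1 \), then \( X \) is projective and of general type.

  In particular, this conclusion holds if \( X \) has non-zero simplicial
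  volume and \( \pi_1(X) \) satisfies the strong Novikov conjecture.
\end{theorem}

\begin{proof}
  If \( k=2n \), then \( \rho \) is essential. If \( k=2n-1 \), Poincar\'e
  duality gives \( \xi\in H^1(X;\bZ) \) with \( \xi\cup\rho^*c\neq0 \). Then
  \( (\rho,\xi)\colon\pi_1(X)\to\Gamma\times\bZ \) is essential, the group
  \( \Gamma\times\bZ \) satisfies the strong Novikov conjecture, and
  \( c \) pulls back to a bounded class on it. So we may assume that
  \( \rho \) is essential in both cases.

  Theorem~\ref{th:essential}(iii) gives \( 2\nu\geq k\geq2n-1 \). Thus
  \( \nu=n \) and Lemma~\ref{le:big} applies.
\end{proof}

If the ordinary index of \( P \) is non-zero, then neither the Novikov
conjecture nor boundedness is required. For K\"ahler manifolds, results of
the next type go back to \cite{Gr2},~\cite{Cam}.

\begin{theorem}
  \label{th:Todd}
  Let \( X \) be a compact connected SKT manifold whose fundamental class
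  is non-zero in \( H_{2n}(\pi_1(X);\bR) \), for example an aspherical one.
  If \( \chi(X,\cO_X)\neq0 \), then \( X \) is projective and of general
  type.
\end{theorem}

\begin{proof}
  Take \( \Gamma=\pi_1(X) \). Proposition~\ref{pro:almost}(ii) and Lemmas
  \ref{le:limit} and~\ref{le:line} give \( Y \), \( L \), \( f \) and
  \( \theta \) as above, but now with regular coefficients. Some class of
  degree \( 2n \) pulls back non-trivially to \( Y \). By
  Proposition~\ref{pro:bounded}(ii), \( \theta \) is positive definite
  somewhere, and we use Lemma~\ref{le:big}.
\end{proof}

\begin{remark}
  The following examples show the roles of the hypotheses in
  Theorem~\ref{th:main}. Let \( C \) be a curve of genus at least two.
  The product of \( C^{n-1} \) with an elliptic curve shows that the
  theorem fails for \( k=2n-2 \). The product of \( C^{n-2} \) with a
  Kodaira surface is aspherical, SKT and not K\"ahler, as are the
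  non-toral nilmanifolds of~\cite{FPS}, so boundedness cannot be dropped.
  Finally, Hironaka's construction gives non-projective modifications of
  \( C^n \) for \( n\geq3 \), so the SKT metric is needed for projectivity.
\end{remark}

\subsection{Negative curvature}

In the next statement, the negatively curved metric need not be related to
the complex structure in any way.

\begin{corollary}
  \label{co:negative}
  Let \( X \) be an aspherical compact SKT manifold with word hyperbolic
  fundamental group. For example, \( X \) could be homotopy equivalent to a
  closed Riemannian manifold of negative sectional curvature. Then \( X \)
  is projective and its canonical bundle is ample.
\end{corollary}

\begin{proof}
  By Table~\ref{table:groups}, the group \( \pi_1(X) \) satisfies the
  strong Novikov conjecture and its top class is bounded. So \( X \) is
  projective and of general type by Theorem~\ref{th:main}. As \( X \) is
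  K\"ahler and \( \pi_2(X)=0 \), it contains no rational curve. A projective
  manifold of general type without rational curves has ample canonical
  bundle, by the cone and base-point-free theorems; see~\cite{Deb}.
\end{proof}

\subsection{Locally symmetric spaces}

Once \( X \) is known to be K\"ahler, the classical rigidity theorems become
available.

\begin{corollary}
  \label{co:symmetric}
  Let \( X \) be a compact connected SKT manifold of complex dimension
  \( n \). Let \( N \) be a closed connected oriented locally symmetric
  manifold of non-compact type and of real dimension \( k\geq2n-1 \).
  \begin{enumerate}[(i)]
  \item If some continuous map \( X\to N \) is non-zero on
    \( H^k(N;\bR) \), then \( X \) is projective of general type and \( N \)
    is locally Hermitian symmetric.
  \item If \( N \) is a quotient of an irreducible bounded symmetric domain
    of complex dimension at least two by a group of biholomorphisms, and
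    \( X \) is homotopy equivalent to \( N \), then \( X \) is biholomorphic
    to \( N \) or to its conjugate.
  \end{enumerate}
\end{corollary}

\begin{proof}
  (i) We have \( N=B\Gamma \) for \( \Gamma=\pi_1(N) \). By
  Table~\ref{table:groups}, \( \Gamma \) satisfies the strong Novikov
  conjecture and the top class of \( N \) is bounded. So
  Theorem~\ref{th:main} gives the first claim. Choose a K\"ahler metric on
  \( X \). By the Eells--Sampson theorem the map is homotopic to a harmonic
  one. This is surjective, so by Sard's theorem it is a submersion at some
  point. Carlson and Toledo~\cite{CT} show that the existence of such a
  harmonic map from a compact K\"ahler manifold forces \( N \) to be locally
  Hermitian symmetric.

  (ii) By (i), \( X \) is K\"ahler, and for K\"ahler \( X \) the statement is
  Siu's strong rigidity theorem~\cite{Siu1}.
\end{proof}

Thus a closed real, quaternionic or Cayley hyperbolic manifold of real
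dimension at least four has no SKT structure. Nor does the product of a
circle with a closed real hyperbolic manifold of odd dimension at least
three. The obstruction is not one of almost complex or symplectic
topology.

\begin{corollary}
  For every \( n\geq3 \) there is a closed aspherical symplectic manifold
  \( N \) of dimension \( 2n \) such that no closed oriented manifold with a
  map of non-zero degree to \( N \) admits an SKT structure.
\end{corollary}

\begin{proof}
  Let \( M \) be a closed oriented hyperbolic three-manifold that fibres
  over the circle. It carries a closed one-form \( \eta \) and a closed
  two-form \( \phi \) with \( \eta\wedge\phi>0 \). Then
  \( \phi_1+\phi_2+\eta_1\wedge\eta_2 \) is a symplectic form on
  \( M\times M \). For \( C \) a closed oriented hyperbolic surface,
  \( N=M\times M\times C^{n-3} \) is symplectic and locally symmetric of
  non-compact type. It is not locally Hermitian, so
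  Corollary~\ref{co:symmetric}(i) applies.
\end{proof}

\appendix

\section{Results for particular groups}

Each class of countable groups in Table~\ref{table:groups} satisfies the
strong Novikov conjecture, by the reference in the second column. The
third column records the bounded classes used in Section~\ref{sec:main}.
The manifold \( N \) is closed, connected and oriented, and locally
symmetric spaces are of non-compact type.

\begin{table}[h]
  \centering
  \begin{tabular}{@{}lll@{}}
    \toprule
    \( \Gamma \) & Novikov & bounded classes \\
    \midrule
    word hyperbolic & \cite{KS} & all of degree \( \geq2 \) \cite{Mi} \\
    \( \pi_1(N) \), \( N \) locally symmetric & \cite{Kas}
      & top class of \( N \) \cite{LS}, \cite{BK} \\
    \( \pi_1(N) \), \( N \) non-positively curved & \cite{Kas} & --- \\
    linear over a field & \cite{GHW} & --- \\
    coarsely embeddable in Hilbert space & \cite{STY} & --- \\
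    \bottomrule
  \end{tabular}
  \medskip
  \caption{Groups to which Theorem~\ref{th:main} applies}
  \label{table:groups}
\end{table}

\end{document}
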